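# UNIQUENESS OF THE CORE IN WREATH PRODUCT II$_1$ FACTORS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N,P$ be II$_1$ factors and let $G,H$ be countably infinite groups. We show that if $N$ is not hyperfinite, then every isomorphism between $N\wr G$ and an amplification of $P\wr H$ comes, up to an inner automorphism, from a cocycle conjugacy of the Bernoulli actions. In particular, $G\simeq H$. Nothing further is assumed about $P$, $G$ or $H$. For hyperfinite $N$ we reach the same conclusion when $G$ is acylindrically hyperbolic, or discrete and Zariski dense in a simple Lie group, and both groups have trivial amenable radical.

## 0. Introduction.

Crossed products by Bernoulli shifts have been a testing ground for Popa's deformation/rigidity theory since its beginning ([Po1], [Po2]). Given a II$_1$ factor $N$ and a set $I$, write $N_I=\overline{\bigotimes}_I N$. A countable group $G$ acts on $N_G$ by the shift $\sigma$. The crossed product $N\wr G=N_G\rtimes_\sigma G$ is the *wreath product* with *base* $N$ and *core* $N_G$. We ask whether the factor $N\wr G$ determines its core up to unitary conjugacy. When it does, it also determines $G$, and it determines $\sigma$ up to cocycle conjugacy.

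Ioana answered this question for ICC groups in two situations: when both bases are weakly rigid, and when both bases are non-hyperfinite and the groups are amenable ([Io1], Theorems 4.1 and 6.3). Isono and Marrakchi treated arbitrary groups, assuming that both bases are diffuse full factors, possibly of type III. They showed that the groups agree modulo finite normal subgroups ([IM], Theorem D). For II$_1$ factors, our first result removes the fullness assumption, the finite normal subgroups, and every condition on the second base.

**Theorem 0.1.** *Let $N,P$ be II$_1$ factors, with $N$ non-hyperfinite, and let $G,H$ be countably infinite groups. If $t>0$ and $\theta:N\wr G\to(P\wr H)^t$ is an isomorphism, then there is a unitary $u\in(P\wr H)^t$ such that*
$$u\,\theta(N_G)\,u^*=(P_H)^t .$$
*Consequently $G\simeq H$, and under this identification the shift on $N_G$ is cocycle conjugate to the $t$-amplification of the shift on $P_H$.*

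Neither hypothesis can be dropped. If $R$ is the hyperfinite II$_1$ factor, then $R\wr G\simeq R$ for every amenable $G$. If $H$ were allowed to be trivial, we could take $P=N\wr G$.

**Corollary 0.2.** *Let $\Lambda,\Lambda'$ be infinite ICC groups, with $\Lambda$ non-amenable, and let $G,H$ be infinite groups. If $L(\Lambda\wr G)$ and $L(\Lambda'\wr H)$ are stably isomorphic, then $G\simeq H$.*

The proof starts with Ioana's deformation and Popa's spectral gap argument. These give vectors in the basic construction of one core which almost commute with the base of the other. We then move these vectors into the factor itself, using a weak containment which is also central in [BMO] and [IM]. Fullness is avoided by realizing this weak containment along a well chosen sequence of unitaries. Finite normal subgroups are excluded by a study of central sequences in finite index extensions of the core.

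The second part of the paper concerns the remaining base, $R$. For hyperfinite bases, cocycle conjugacy has been obtained from the uniqueness theorems for regular amenable subalgebras of [PV1], [PV2] and [Io2]; see [VV] and [Ve]. Those theorems rely on weak amenability or on amalgamated free product decompositions. For commutative bases, Zhao recently proved Popa's conjecture that the core is the unique Cartan subalgebra whenever the group is non-amenable ([Zh]). We extend one step of that proof to non-commutative bases and obtain the following.

**Theorem 0.3.** *Let $G$ be a countable group satisfying one of the following conditions.*

*(a) $H^2_b(G,\pi)\neq0$ for some mixing unitary representation $\pi$.*

*(b) $G$ is a discrete, Zariski dense subgroup of a connected non-compact simple real Lie group with trivial center.*

*Let $P$ be any II$_1$ factor, $H$ any countably infinite group, and $\theta:R\wr G\to(P\wr H)^t$ an isomorphism. Then $P\simeq R$. Moreover, there are a finite normal subgroup $K\subset G$, an amenable normal subgroup $L\subset H$ and a unitary $u$ such that*
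$$u\,\theta(R_G\rtimes K)\,u^*=(P_H\rtimes L)^t\qquad\text{and}\qquad G/K\simeq H/L .$$
*In particular, if $G$ and $H$ have trivial amenable radical, the conclusion of Theorem 0.1 holds.*

Condition (a) defines the class $\mathcal C$ of Monod and Shalom ([MS]). It holds for all acylindrically hyperbolic groups ([Ha], [HO]).

Ideally, Theorem 0.1 would hold whenever $N\wr G$ itself is non-hyperfinite. We neither prove nor disprove this. For $N=R$ and a general non-amenable $G$ we obtain only Proposition 5.1, and we do not know whether $K$ and $L$ in Theorem 0.3 can always be taken trivial.

Section 1 fixes notation and gives two conjugacy lemmas. In Section 2 we show that, for non-hyperfinite $N$, a corner of each core embeds into the other. Theorem 0.1 is proved in Section 3. Section 4 shows that the two cores are never in coarse position when the base is $R$ and the groups are non-amenable. Theorem 0.3 is deduced in Section 5.

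## 1. Technical results.

Discrete groups are countable and von Neumann algebras have separable predual. We call an $A$-$B$-bimodule *coarse* if it embeds into a multiple of $L^2(A)\otimes L^2(B)$. Equivalently, the two actions extend to a normal representation of $A\overline\otimes B^{\rm op}$. We will use the Powers–Størmer inequality $\|S^{1/2}-T^{1/2}\|_2^2\le\|S-T\|_1$, as well as Popa's intertwining theorem.

**Theorem 1.1 ([Po1]).** *Let $(M,\tau)$ be a finite von Neumann algebra, let $Q\subset pMp$ and $B\subset M$ be von Neumann subalgebras, and let $\mathcal U\subset\mathcal U(Q)$ be a group generating $Q$. The following are equivalent.*

*(i) $Q'\cap p\langle M,e_B\rangle p$ contains a non-zero projection of finite trace. In other words, $pL^2(M)$ contains a non-zero $Q$-$B$-subbimodule of finite right dimension.*

*(ii) There is no sequence $a_m\in\mathcal U$ with $\|E_B(xa_my)\|_2\to0$ for all $x,y\in M$.*

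In this case we write $Q\prec B$. For subfactors, this relation is unaffected by amplification.

*Notation 1.2.* We fix II$_1$ factors $N,P$, infinite groups $G,H$ and an isomorphism $N\wr G\simeq(P\wr H)^t$. Choose an integer $n\ge t$ and put
$$\mathcal B=\mathbb M_n\otimes P_H,\qquad \mathcal M=\mathbb M_n\otimes(P\wr H)=\mathcal B\rtimes H .$$
We write $N_g$ and $P_h$ for the copies of the bases at single sites. The canonical unitaries are $u_g$ and $v_h$, and both shifts are denoted by $\sigma$. Take a projection $p\in\mathbb M_n\otimes P_e$ of trace $t/n$, and identify
$$M=N\wr G=p\mathcal Mp,\qquad A=N_G,\qquad B=p\mathcal Bp .$$
The shifts are outer, so $A'\cap M=B'\cap M=\mathbb C$. If $e\notin I\subset H$, then $P_I$ commutes with $p$, and we also regard it as the subalgebra $P_Ip$ of $B$. Fix finitely many elements
$$y_k\in p(\mathbb M_n\otimes P_e)\quad\text{with}\quad\sum_k y_k^*y_k=1.\tag{1.a}$$

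Choose partial isometries $w_h\in\mathbb M_n\otimes P_{\{e,h\}}$ from $\sigma_h(p)$ to $p$, with $w_e=p$. Then $v_h'=w_hv_h$ is a unitary of $M$ normalizing $B$, and
$$v'_hv'_k\in\mathcal U(B)v'_{hk},\qquad L^2(M)=\bigoplus_h L^2(B)v'_h .$$
The automorphism $\beta_h=\operatorname{Ad}v'_h$ of $B$ agrees with the shift on $P_l$ for $l\ne e,h^{-1}$.

The first lemma is a variant of [Io1], Corollary 1.2.

**Lemma 1.3.** *If $P_{H\setminus F}\prec A$ for some finite set $F\ni e$, then $B\prec A$.*

*Proof.* For finite $S\subset G$ let $e_S=\sum_{g\in S}u_ge_Au_g^*$. Call a bounded set $X\subset M$ *tight* if $\sup_{x\in X}\|x-e_S(x)\|_2\to0$ as $S\nearrow G$. Singletons are tight, and so are sums of tight sets. Products of tight sets are also tight, because $\|e_S(x)\|\le|S|\,\|x\|$ and $e_S(x)e_{S'}(y)$ lies in the range of $e_{SS'}$.

Write $B=Q_1\overline\otimes Q_2$, where $Q_1=P_{H\setminus F}$ and $Q_2=p(\mathbb M_n\otimes P_F)p$. The $Q_1$-$A$-subbimodules of $L^2(M)$ of finite right dimension form a directed family. Their closed span is a non-zero $B$-$M$-bimodule, so it is $L^2(M)$. Thus, given $\varepsilon>0$, there is a finite trace projection $f\in Q_1'\cap\langle M,e_A\rangle$ with $\|f(1)-1\|_2<\varepsilon$. For $x\in(Q_1)_1$ we get
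$$\|x-e_S(x)\|_2\le\varepsilon+\|(1-e_S)f(x)\|_2\le\varepsilon+\|(1-e_S)f\|_{2,\rm Tr}.$$
Hence $(Q_1)_1$ is tight.

Choose $h$ with $hF\cap F=\emptyset$. Each $x\in(Q_2)_1$ has the form $\sum_{i,j}p\,e_{ij}v_h^*c_{ij}v_h\,p$, with matrix units $e_{ij}\in\mathbb M_n$ and $c_{ij}\in(P_{H\setminus F})_1$. By (1.a),
$$x=\sum_{i,j,k}(p\,e_{ij}v_h^*y_k^*)\,(c_{ij}p)\,(y_kv_hp).$$
So $(Q_2)_1$ is tight, and therefore so is the group $\mathcal U(Q_1)\mathcal U(Q_2)$. Theorem 1.1 gives $B\prec A$. $\blacksquare$

Let $\mathcal N\subset\mathbb B(L^2(M))$ be the von Neumann algebra generated by the left action of $A$ and the right action of $B$, and let $Z$ be its center. The unitaries $\xi\mapsto u_g\xi v_h'^*$ normalize $\mathcal N$ and induce an action of $G\times H$ on $Z$.

Each of $G$ and $H$ acts ergodically on $Z$. Indeed, an $H$-invariant element of $Z$ commutes with the right action of $M$ and the left action of $A$, so it lies in $A'\cap M=\mathbb C$. The argument for $G$ is the same.

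The next lemma takes the place of [IPP], 8.4.

**Lemma 1.4.** *Suppose that $Z$ has a minimal projection $z$, and let $K\subset G$ and $L\subset H$ be its stabilizers. Then $K$ and $L$ are normal and $G/K\simeq H/L$. If $C$ is the algebra generated by $B$ and $\{v'_l\}_{l\in L}$, then there is $u\in\mathcal U(M)$ such that $u^*(A\rtimes K)u=C$ and $zL^2(M)=uL^2(C)$.*

*Proof.* By ergodicity, $Z$ is atomic and both groups act transitively on its atoms. Since the two actions commute, $K$ and $L$ are normal and the quotients are isomorphic.

The space $\mathcal X=zL^2(M)$ is an $(A\rtimes K)$-$C$-bimodule. It is orthogonal to $u_g\mathcal X$ for $g\notin K$, and to $\mathcal Xv_h'$ for $h\notin L$. Thus
$$\xi\eta^*\in L^1(A\rtimes K),\qquad\eta^*\xi\in L^1(C),\qquad\forall\,\xi,\eta\in\mathcal X.\tag{1.b}$$
Let $\xi=v|\xi|$ be the polar decomposition of a non-zero $\xi\in\mathcal X$. Then $|\xi|\in L^2(C)$, so $v\in\mathcal X$.

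Both $A\rtimes K$ and $C$ are II$_1$ factors. After shrinking $v$, we may assume that $1/\tau(v^*v)$ is an integer. Choose partial isometries $a_i\in A\rtimes K$ and $c_i\in C$ with $a_i^*a_i=vv^*$, $c_i^*c_i=v^*v$ and $\sum a_ia_i^*=\sum c_ic_i^*=1$. Then $u=\sum a_ivc_i^*$ is a unitary in $\mathcal X$, and both equalities follow from (1.b). $\blacksquare$

## 2. Almost central vectors and embeddings of the cores.

In Sections 2 and 3 we assume that $N$ is not hyperfinite. By Connes' theorem ([Co1]), there are a finite set $\mathcal S\subset\mathcal U(N_e)$ and a constant $\kappa$ such that
$$\|\xi\|\le\kappa D(\xi),\qquad\text{where}\quad D(\xi)=\Big(\sum_{u\in\mathcal S}\|u\xi-\xi u\|^2\Big)^{1/2},\tag{2.a}$$
for every vector $\xi$ in a coarse $N_e$-bimodule. We say that an $N_e$-bimodule *has a gap* if it satisfies (2.a) with some constant.

As observed in [Io1], Section 5, $L^2(A)u_g$ is a coarse $N_e$-bimodule for $g\neq e$, because the two actions take place at different sites. Hence
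$$\|x-E_A(x)\|_2\le\kappa D(x),\qquad\forall x\in M.\tag{2.b}$$

The proof of the next proposition uses the deformation of [Io1], the spectral gap argument of [Po2], and Peterson's passage from a subalgebra to its normalizer ([Pe]). Compare also [IPV], Section 4. In this section, 2-norms refer to the trace of $\mathcal M$.

**Proposition 2.1.** *The $N_e$-bimodule $pL^2(\langle\mathcal M,e_{\mathcal B}\rangle)p$ does not have a gap.*

*Proof.* Assume that it does. Put $\tilde P=P*L(\mathbb Z)$, $\tilde{\mathcal B}=\mathbb M_n\otimes\tilde P_H$ and $\tilde{\mathcal M}=\tilde{\mathcal B}\rtimes H$. Write the generator of $L(\mathbb Z)$ as $\exp(ik)$, with $k=k^*\in L(\mathbb Z)$ its principal argument. Let $\alpha_s\in\operatorname{Aut}(\tilde{\mathcal M})$ act by $\operatorname{Ad}\exp(isk)$ at every site and fix $\mathbb M_n$ and the $v_h$. Let $\rho_s=|\tau(\exp(isk))|^2$, so that $\rho_s<1$ for $s\ne0$.

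The map $E_{\mathcal M}\alpha_s$ multiplies an elementary tensor with $j$ centered legs by $\rho_s^j$. It is therefore a positive contraction on $L^2(\mathcal M)$. Setting $\delta_s=(1-E_{\mathcal M})\alpha_s$, we obtain
$$\|\alpha_s(x)-x\|_2^2\le2\|\delta_s(x)\|_2^2,\qquad\forall x\in\mathcal M.\tag{2.c}$$

Let $\mathcal K=L^2(\tilde{\mathcal M})\ominus L^2(\mathcal M)$. Then $\mathcal K=\bigoplus_S\mathcal K_S$, where $S$ runs over the non-empty finite subsets of $H$. Here $\mathcal K_S$ is spanned by the elements $cv_h$, with $c$ an elementary tensor whose legs lie in $\tilde P\ominus P$ on $S$ and in $P$ off $S$. Each $\mathcal K_S$ is a $\mathcal B$-$\mathcal M$-bimodule, and $v_h\mathcal K_S=\mathcal K_{hS}$.

*Fact 1. The $N_e$-bimodule $p\mathcal Kp$ has a gap.*

The formula
$$W\xi=|S|^{-1/2}\sum_{h\in S}v_h\otimes v_h^*\xi,\qquad\xi\in\mathcal K_S,$$
defines an $\mathcal M$-bimodular isometry $W:\mathcal K\to L^2(\mathcal M)\otimes_{\mathcal B}\mathcal K$. On the target, the left action extends normally to $\langle\mathcal M,e_{\mathcal B}\rangle$, and this extension commutes with the right action.

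For a unit vector $\xi\in p\mathcal Kp$, let $T=pTp$ be the density of the state that $W\xi$ defines on $\langle\mathcal M,e_{\mathcal B}\rangle$. For $u\in\mathcal S$,
$$\|[u,T^{1/2}]\|_2^2\le\|uTu^*-T\|_1\le2\|u\xi-\xi u\| .$$
By our assumption, $D(T^{1/2})$ is bounded below independently of $\xi$. Hence so is $D(\xi)$.

Let $\mathcal U$ be the group generated by the $\mathcal U(N_g)$, $g\in G$. Let $\mathcal G=\{au_g\mid a\in\mathcal U,\ g\in G\}$.

*Fact 2. As $s\to0$, $\alpha_s\to{\rm id}$ uniformly on $\mathcal G$ in 2-norm.*

If $a\in\mathcal U(N_{G\setminus\{e\}})$ and $u\in\mathcal S$, then $\alpha_s(a)$ commutes with $\alpha_s(u)$. Hence
$$\|[u,p\delta_s(a)p]\|_2\le2\|\alpha_s(u)-u\|_2,\qquad\|\delta_s(a)-p\delta_s(a)p\|_2\le2\|\alpha_s(p)-p\|_2 .$$
By Fact 1 and (2.c), the convergence is uniform on $\mathcal U(N_{G\setminus\{e\}})$. Since $N_e=u_g^*N_gu_g$, it is uniform on $\mathcal U(N_e)$ too, and hence on $\mathcal U$.

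Our assumption excludes non-zero $A$-central vectors in $pL^2(\langle\mathcal M,e_{\mathcal B}\rangle)p$. So Theorem 1.1 gives $a_m\in\mathcal U$ with $\|E_{\mathcal B}(a_mv_h^*)\|_2\to0$ for all $h$. We claim that
$$\|E_{\mathcal M}(\xi a_m\eta^*)\|_1\to0,\qquad\forall\,\xi,\eta\in\mathcal K.\tag{2.d}$$
By density, it suffices to take spanning elements $\xi=cv_l\in\mathcal K_S$ and $\eta=c'v_{l'}\in\mathcal K_{S'}$. For $b\in\mathcal B$ we have $E_{\mathcal M}(\xi bv_h\eta^*)=0$ unless $lhl'^{-1}S'=S$. Only finitely many $h$ satisfy this, which proves (2.d).

Suppose now that $\|\alpha_s(a)-a\|_2\le\varepsilon$ on $\mathcal U$. Let $w\in\mathcal G$ and put $a_m'=wa_mw^*\in\mathcal U$. From $a_m'^*wa_m=w$ we get
$$\|a_m'^*\delta_s(w)a_m-\delta_s(w)\|_2\le2\varepsilon .$$
On the other hand, $\langle a_m'^*\delta_s(w)a_m,\delta_s(w)\rangle\to0$ by (2.d). Thus $\|\delta_s(w)\|_2\le2\varepsilon$, and Fact 2 follows from (2.c).

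To finish, fix $s\neq0$ such that $\|\alpha_s(w)-w\|_2\le\|p\|_2/2$ on $\mathcal G$. Let $V$ be the element of least 2-norm in the closed convex hull of $\{\alpha_s(w)w^*\mid w\in\mathcal G\}$. Then $V=\alpha_s(p)Vp\ne0$, and $\alpha_s(x)V=Vx$ for all $x\in M$.

Let $b\in P$ be a unitary of trace zero, and let $b_l$ be its copy at the site $l\neq e$. Then $\alpha_s(b_l)V=Vb_l$. Approximating $V$ by finite sums $\sum c_hv_h$ with finitely supported coefficients, we find
$$\|V\|_2^2=\lim_{l\to\infty}\langle\alpha_s(b_l)V,Vb_l\rangle=\rho_s\|E_{\tilde{\mathcal B}}(V)\|_2^2 .$$
This contradicts $\rho_s<1$. $\blacksquare$

The vectors given by Proposition 2.1 say that $N_e$ is close, in a weak sense, to $B$. We use them to get an actual embedding in the opposite direction.

**Proposition 2.2.** *We have $B\prec A$.*

*Proof.* By (1.a), the span of $Me_{\mathcal B}M$ is dense in $pL^2(\langle\mathcal M,e_{\mathcal B}\rangle)p$. So Proposition 2.1 gives a finite sum $\zeta=\sum_ix_ie_{\mathcal B}x'_i$, with $x_i,x_i'\in M$, such that $\kappa D(\zeta)<\|\zeta\|$.

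Assume that $B\not\prec A$. By Lemma 1.3, $P_{H\setminus F}\not\prec A$ for every finite set $F\ni e$. Take finite sets $F_m\nearrow H$ containing $e$, points $l_m\notin F_m$, and trace zero unitaries $z_m\in P_{l_m}$. Put $F_m'=F_m\cup F_m^{-1}l_m$. By Theorem 1.1, there is $c_m\in\mathcal U(P_{H\setminus F_m'})$ such that $b_m=c_mz_m$ satisfies
$$\|E_A(x_ib_mx_i')\|_2\le1/m,\qquad\forall i.\tag{2.e}$$

We have $b_m\in P_{H\setminus F_m}$. For $h\in F_m\setminus\{e\}$, the unitary $\sigma_h(b_m)$ lies in $P_{H\setminus\{l_m\}}$, so $\tau(b_m^*\sigma_h(b_m))=0$. If $c,c'\in\mathcal B$ are finitely supported and $m$ is large, then
$$\tau(b_m^*\,cv_h\,b_m\,v_k^*c')=\delta_{h,k}\,\tau(cc')\,\tau(b_m^*\sigma_h(b_m)).$$
By approximation in 2-norm, it follows that $\tau(b_m^*xb_my)\to\tau(E_{\mathcal B}(x)y)$ for all $x,y\in\mathcal M$. Equivalently,
$$\langle xb_my,\,x'b_my'\rangle\longrightarrow\langle xe_{\mathcal B}y,\,x'e_{\mathcal B}y'\rangle,\qquad\forall\,x,y,x',y'\in\mathcal M .$$

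Therefore the elements $\zeta_m=\sum_ix_ib_mx_i'\in M$ satisfy $\|\zeta_m\|_2\to\|\zeta\|$ and $D(\zeta_m)\to D(\zeta)$. By (2.e), $\|E_A(\zeta_m)\|_2\to0$. Now (2.b) gives $\|\zeta\|\le\kappa D(\zeta)$, a contradiction. $\blacksquare$

**Corollary 2.3.** *The factor $P$ is not hyperfinite, and both $B\prec A$ and $A\prec B$ hold. Moreover, every bounded sequence $x_m\in M$ which asymptotically commutes with $B$ satisfies $\|x_m-E_B(x_m)\|_2\to0$.*

*Proof.* If $P$ were hyperfinite, then $L^2(\mathcal M)\otimes_{\mathcal B}L^2(\mathcal M)$ would be weakly contained in the coarse $\mathcal M$-bimodule. Since (2.a) passes to weakly contained bimodules, this would contradict Proposition 2.1. We may therefore apply Proposition 2.2 to the isomorphism $P\wr H\simeq(N\wr G)^{1/t}$, which gives $A\prec B$.

For the last assertion, fix $l\neq e$. Then $L^2(M)\ominus L^2(B)$ is a coarse $P_l$-bimodule, and Connes' inequality for $P$ applies. $\blacksquare$

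## 3. Central sequences and conjugacy of the cores.

Corollary 2.3 identifies the cores up to finite index. To go further we need a lemma on bimodules which are trivial at almost every site. It is modelled on Connes' description of the centrally trivial automorphisms of an infinite tensor product ([Co2]). For an $A$-bimodule $\mathcal F$ and $g\in G$, let $\mathcal F^g$ be the bimodule obtained by composing both actions with $\sigma_g^{-1}$.

**Lemma 3.1.** *Let $\mathcal F$ be an irreducible $A$-bimodule such that $\mathcal F^g\simeq\mathcal F$ for infinitely many $g$. Suppose that $\mathcal F$ has a non-zero $N_{G\setminus F}$-central vector, for some finite set $F$. Then $\mathcal F\simeq L^2(A)$.*

*Proof.* Let $\mathcal F_0$ be the space of $N_{G\setminus F}$-central vectors. It is an $N_F$-bimodule, and by irreducibility $N_{G\setminus F}\mathcal F_0$ is total in $\mathcal F$.

Choose $g$ with $\mathcal F^g\simeq\mathcal F$ and $gF\cap F=\emptyset$. Then $\mathcal F$ has a non-zero $N_{G\setminus gF}$-central vector $\eta$, which is in particular $N_F$-central. For some $x\in N_{G\setminus F}$, the projection of $x\eta$ onto $\mathcal F_0$ is non-zero. This projection commutes with both $N_F$ and $N_{G\setminus F}$. So $\mathcal F$ has a non-zero $A$-central vector, and $\mathcal F\simeq L^2(A)$. $\blacksquare$

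**Proposition 3.2.** *There is $u\in\mathcal U(M)$ such that $u^*Au\subset B$.*

*Proof.* By Corollary 2.3, $L^2(M)$ has non-zero $A$-$B$-subbimodules $\mathcal H_1$ and $\mathcal H_2$ of finite left and finite right dimension, respectively. Since $B'\cap M=\mathbb C$, the translates $u_g\mathcal H_1$ span $L^2(M)$. Projecting a suitable translate into $\mathcal H_2$ gives a non-zero subbimodule with both dimensions finite. This contains an irreducible subbimodule $\mathcal H$.

The central support $z$ of the projection onto $\mathcal H$ is a minimal projection of $Z$, and all irreducible subbimodules of $zL^2(M)$ are isomorphic to $\mathcal H$. Let $K,L,C,u$ be as in Lemma 1.4. Replacing $A$, $u_g$, $\mathcal H$ by $u^*Au$, $u^*u_gu$, $u^*\mathcal H$, we may assume that
$$A\rtimes K=C\supset B,\qquad\mathcal H\subset L^2(C).$$
It remains to show that $L=\{e\}$.

Let $\tilde B$ be the commutant of the right action of $B$ on $\mathcal H$. Then $A\subset\tilde B$ is an irreducible subfactor of finite index. If $(g,h)\in G\times H$ fixes $z$, then $u_g\mathcal Hv_h'^*\simeq\mathcal H$. So there is a unitary $U_{g,h}$ on $\mathcal H$ with
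$$U_{g,h}(a\xi b)=\sigma_g(a)\,U_{g,h}(\xi)\,\beta_h(b),\qquad a\in A,\ b\in B.\tag{3.a}$$

This has two consequences. First, the unitaries $U_{k,e}$, $k\in K$, lie in $\tilde B$ and implement the automorphisms $\sigma_k$. By outerness they are pairwise orthogonal over $A$, so $K$ is finite. Second, for every $g\in G$ there is $h$ such that $(g,h)$ fixes $z$. Then $\operatorname{Ad}U_{g,h}$ extends $\sigma_g$ to $\tilde B$, and so
$$L^2(\tilde B)^g\simeq L^2(\tilde B)\quad\text{as $A$-bimodules},\qquad\forall g\in G.\tag{3.b}$$

*Claim. Every irreducible $A$-subbimodule $\mathcal F\subset L^2(\tilde B)$ is isomorphic to $L^2(A)u_k$ for some $k\in K$.*

For a finite set $F=KF\subset G$, let $D_F$ be the algebra of $K$-fixed points in $N_{G\setminus F}$. Let $F_m\nearrow G$ be such sets and let $a_m\in\mathcal U(D_{F_m})$. Then $(a_m)$ is a central sequence of $C=A\rtimes K$. By Corollary 2.3, $\|a_m-E_B(a_m)\|_2\to0$. Thus $\|a_m\xi-\xi E_B(a_m)\|\to0$ for all $\xi\in\mathcal H$. Since $\tilde B$ commutes with the right action of $B$, it follows that $(a_m)$ is a central sequence of $\tilde B$.

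The sequence $(a_m)$ was arbitrary. So, given a unit vector of $\mathcal F$, there is $F$ such that conjugation by $\mathcal U(D_F)$ moves it by at most $1/2$. Averaging gives a non-zero $D_F$-central vector $\xi\in\mathcal F$.

Let $E=|K|^{-1}\sum_{k\in K}\sigma_k$. Let $(m_i)$ be a finite Pimsner–Popa basis of $N_{G\setminus F}$ over $D_F$ ([PP]), so that $x=\sum m_iE(m_i^*x)=\sum E(xm_i)m_i^*$. Put
$$\xi_k=\sum_im_i\,\xi\,\sigma_k(m_i^*),\qquad k\in K .$$
For $x\in N_{G\setminus F}$ we have
$$x\xi_k=\sum_{i,j}m_j\,\xi\,\sigma_k\big(E(m_j^*xm_i)m_i^*\big)=\xi_k\sigma_k(x).$$
Also $\sum_k\xi_k=|K|\xi$, so some $\xi_k$ is non-zero. Let $\mathcal F'$ be $\mathcal F$ with its right action composed with this $\sigma_k$. Then $\mathcal F'$ has a non-zero $N_{G\setminus F}$-central vector.

There are only finitely many classes of bimodules obtained from irreducible summands of $L^2(\tilde B)$ by twisting the right action with an element of $K$. By (3.b) and the normality of $K$, the group $G$ permutes these classes. So the class of $\mathcal F'$ has a finite index stabilizer. Lemma 3.1 gives $\mathcal F'\simeq L^2(A)$, which proves the claim.

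Since $A'\cap\tilde B=\mathbb C$, the claim shows that $L^2(\tilde B)\ominus L^2(A)$ is a sum of bimodules $L^2(A)u_k$ with $k\neq e$. By (2.a), every central sequence of $\tilde B$ asymptotically lies in $A$.

Take $h_m\to\infty$ in $H$ and trace zero unitaries $b_m\in P_{h_m}$. They form a central sequence of $B$. Write $\mathcal H=q(\mathbb C^r\otimes L^2(B))$ as a right $B$-module, so that $\tilde B=q(\mathbb M_r\otimes B)q$. Then $\tilde b_m=q(1\otimes b_m)q$ is a central sequence of $\tilde B$, and $\|\tilde b_m\xi-\xi b_m\|\to0$ for all $\xi\in\mathcal H$. Hence $a_m=E_A(\tilde b_m)$ satisfies
$$\|a_m\xi-\xi b_m\|\to0,\qquad\forall\xi\in\mathcal H .$$

Let $l\in L$. Applying $U_{e,l}$ and using (3.a), we get the same relation with $\beta_l(b_m)$ in place of $b_m$. Therefore $\|\beta_l(b_m)-b_m\|_2\to0$. For $l\ne e$ this distance is eventually $\sqrt2$. So $L=\{e\}$. $\blacksquare$

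*Proof of Theorem 0.1.* Apply Proposition 3.2 to the given isomorphism and to $P\wr H\simeq(N\wr G)^{1/t}$, and amplify the second conclusion by $t$. This gives $u,v\in\mathcal U(M)$ with $uAu^*\subset B$ and $vBv^*\subset A$.

Put $w=vu$. Then $L^2(A)w$ is an $A$-subbimodule of $L^2(M)$ of left dimension one. The bimodules $L^2(A)u_g$ are irreducible and pairwise non-isomorphic, so $L^2(A)w=L^2(A)u_g$ for some $g$. Hence $w$ normalizes $A$, which forces $uAu^*=B$.

The normalizer of $B$ modulo $\mathcal U(B)$ is now identified both with $G$ and with $H$. Thus there is an isomorphism $\delta:G\to H$ with $uu_gu^*\in\mathcal U(B)v'_{\delta(g)}$. This is the asserted cocycle conjugacy. $\blacksquare$

Corollary 0.2 follows, since $L(\Lambda\wr G)=L(\Lambda)\wr G$.

## 4. An inequality for Bernoulli extensions.

The strategy of this section is due to Zhao ([Zh], Sections 3 and 4), who works with two Cartan subalgebras. If they were in coarse position, a compression estimate would make the deformation bimodule coarse as well. That would yield weak compactness in the sense of [OP].

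The following lemma plays the role of [Zh], Theorem 4.1, and allows non-commutative coefficients. From that proof we borrow the splitting of one coordinate into many independent signs, together with the identity (4.a). The barrier argument used there is replaced by concavity of the square root.

Fix $0<r\le1/2$. Give $X=\{0,1\}^G$ the product measure under which each coordinate $\epsilon_g$ equals $1$ with probability $r$.

**Lemma 4.1.** *Let $G\curvearrowright(\mathcal A,\tau)$ be a trace preserving action. Put $\mathcal D=\mathcal A\overline\otimes L^\infty(X)$, with the diagonal action, and $\mathcal P=\mathcal A\rtimes G$. If $\rho\in L^1(\mathcal D\rtimes G)_+$ and $E_{\mathcal D}(\rho)\le1$, then*
$$|\tau(\rho(\epsilon_e-r))|\le5\,\tau\big(E_{\mathcal P}(\rho)^{1/2}\big).$$

*Proof.* Both sides are continuous in $\|\cdot\|_1$. Replacing $\rho$ by $(1-\frac1k)\min(\rho,k)+\frac1k$, we may assume that $\rho$ is bounded and invertible.

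Fix $m$, let $d_1,\dots,d_m$ be independent uniform signs, and put $x=m^{-1/2}\sum_j d_j$. Couple these signs with a variable $\epsilon\in\{0,1\}$ by
$$\mathbb P(\epsilon=1\mid d_1,\dots,d_m)=r(1+\operatorname{sgn}x).$$
Then $\mathbb P(\epsilon=1)=r$, and $\mathbb E(x\mid\epsilon)=\lambda(\epsilon-r)$ with $\lambda=\mathbb E|x|/(1-r)$. Since $\mathbb Ex^2=1$ and $\mathbb Ex^4\le3$, Hölder's inequality gives $\lambda\ge3^{-1/2}$.

Use this coupling independently at every site. This embeds $\mathcal D\rtimes G$ into a larger crossed product. From now on, $d_j$ and $x$ denote the variables at the site $e$. We have $\tau(\rho x)=\lambda\,\tau(\rho(\epsilon_e-r))$.

Let $\mathcal D_j$ be generated by $\mathcal A$ and the first $j$ signs at all sites, and let $\mathcal P_j=\mathcal D_j\rtimes G$. In particular $\mathcal P_0=\mathcal P$. By independence, checking on elements $y=cu_g$,
$$E_{\mathcal P_{j-1}}(d_j)=0,\qquad E_{\mathcal P_{j-1}}(d_jyd_j)=E_{\mathcal D_{j-1}}(y),\quad\forall y\in\mathcal P_{j-1}.\tag{4.a}$$

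Put
$$\rho_j=E_{\mathcal P_j}(\rho),\qquad s_j=\rho_j^{1/2},\qquad\Delta_j=s_j-s_{j-1},\qquad a_j=\|s_{j-1}^{-1/2}\Delta_j\|_2 .$$
Since $\tau(s_{j-1}^{-1}\rho_j)=\tau(s_{j-1})$, expanding the square gives $a_j^2=2\tau(s_{j-1})-2\tau(s_j)$. Hence $\tau(s_j)\le\tau(s_0)$ and $\sum_ja_j^2\le2\tau(s_0)$.

By (4.a) and the inequality $E_{\mathcal D_{j-1}}(\rho)\le1$,
$$\tau(\rho_{j-1}d_js_{j-1}d_j)=\tau\big(E_{\mathcal D_{j-1}}(\rho)\,E_{\mathcal D_{j-1}}(s_{j-1})\big)\le\tau(s_0).$$
Let $c_j=\|\rho_j-\rho_{j-1}\|_2$. Since $\|s_{j-1}\|_2\le1$, we deduce that for $i\in\{j-1,j\}$,
$$\|s_id_js_{j-1}^{1/2}\|_2^2=\tau(\rho_id_js_{j-1}d_j)\le\tau(s_0)+c_j .$$
Writing $\tau(\Delta_js_id_j)=\tau(s_{j-1}^{-1/2}\Delta_j\cdot s_id_js_{j-1}^{1/2})$, we get
$$|\tau(\Delta_js_id_j)|\le a_j(\tau(s_0)+c_j)^{1/2}.$$

Now $\rho_j-\rho_{j-1}=\Delta_js_j+s_{j-1}\Delta_j$, and $\tau(s_{j-1}\Delta_jd_j)$ is the complex conjugate of $\tau(\Delta_js_{j-1}d_j)$. Therefore
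$$|\tau(\rho d_j)|=|\tau((\rho_j-\rho_{j-1})d_j)|\le2a_j(\tau(s_0)+c_j)^{1/2}.$$
Martingale differences are orthogonal, so $\sum_jc_j\le m^{1/2}\|\rho\|_2$. By the Cauchy–Schwarz inequality,
$$|\tau(\rho x)|\le2\,(2\tau(s_0))^{1/2}\big(\tau(s_0)+m^{-1/2}\|\rho\|_2\big)^{1/2}.$$
Letting $m\to\infty$ proves the lemma, with the constant $2\sqrt6<5$. $\blacksquare$

For the rest of the paper, $M$ carries its normalized trace. When $P=R$, we fix increasing unital matrix subfactors $B_m\subset B$ with weakly dense union.

**Proposition 4.2.** *If $N=P=R$ and $H$ is non-amenable, then $L^2(M)$ has no non-zero coarse $A$-$B$-subbimodule.*

*Proof.* Suppose that it has one. Then it contains a copy of $L^2(A\overline\otimes B^{\rm op})f$ for some non-zero projection $f$. The vector $\zeta\in L^2(M)$ corresponding to $f$ satisfies
$$\langle y\cdot\zeta,\zeta\rangle\le(\tau\otimes\tau)(y),\qquad\forall y\in(A\overline\otimes B^{\rm op})_+.\tag{4.b}$$

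Write $N=\mathbb M_2\otimes Q$ with $Q\simeq R$, and let $z,z'\in\mathbb M_2$ be anticommuting self-adjoint unitaries. Put $\hat M=(A\overline\otimes L^\infty(X))\rtimes G$. Let $\gamma\in\operatorname{Aut}(\hat M)$ fix $L^\infty(X)\rtimes G$ and act on $A$, over the point $\epsilon\in X$, by $\bigotimes_g\operatorname{Ad}z^{\epsilon_g}$. Let $\mathcal H_r$ be $L^2(\hat M)$ with the $M$-bimodule structure $x\cdot\xi\cdot y=\gamma(x)\xi y$. Checking on finitely supported elements, we see that
$$\lim_{r\to0}\|x\cdot1-1\cdot x\|=0,\qquad\forall x\in M.\tag{4.c}$$

*Fact 1. The $M$-bimodule $\mathcal H_r$ is irreducible.*

For $\phi\in L^\infty(X)$ we have $z'_g\cdot\phi\cdot z'_g=(1-2\epsilon_g)\phi$. So the subbimodule generated by $1$ contains $L^2(X)$, and hence is all of $\mathcal H_r$.

Let $T$ be a bimodule endomorphism. As $\gamma$ fixes $Q\wr G$, the vector $T(1)$ commutes with $Q\wr G$. The $Q_G$-central vectors form the space $L^2((\mathbb M_2)_G\overline\otimes L^\infty(X))$, on which $G$ acts ergodically. Thus $T(1)\in\mathbb C1$, and $T$ is scalar.

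*Fact 2. As a $B$-$B$-bimodule, $\mathcal H_r$ is coarse.*

Put $\eta=\epsilon_e\zeta\in\mathcal H_r$. Define a normal positive functional on $\hat M\otimes B_m^{\rm op}$ by
$$\varphi(x\otimes b^{\rm op})=\langle\gamma(x)\eta b,\eta\rangle .$$
Applying (4.b) over each point of $X$ shows that $\varphi$ is dominated by the trace on $A\overline\otimes L^\infty(X)\otimes B_m^{\rm op}$. Moreover $\varphi(\epsilon_e-r)=r(1-r)\|\zeta\|^2$. Apply Lemma 4.1 to $\mathcal A=A\otimes B_m^{\rm op}$, with $G$ acting trivially on $B_m^{\rm op}$. It shows that the density $\rho_m$ of $\varphi$ on $M\otimes B_m^{\rm op}$ satisfies
$$\tau(\rho_m^{1/2})\ge c:=r(1-r)\|\zeta\|^2/5 .$$

Let $s_m$ be the square root of the density of $\varphi$ on $B_m\otimes B_m^{\rm op}$. By operator concavity of the square root, $\tau(s_m)\ge c$. The sequence $(s_m)$ is bounded in $L^2(B\overline\otimes B^{\rm op})$, so a subsequence converges weakly to some $s\neq0$. For $y\in\bigcup_mB_m\otimes B_m^{\rm op}$,
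$$\|ys\|_2\le\lim_m\|ys_m\|_2=\|y\cdot\eta\|.$$
Hence $y\cdot\eta\mapsto ys$ extends to a non-zero bounded map of $B$-bimodules. By polar decomposition, $\mathcal H_r$ has a non-zero coarse $B$-$B$-subbimodule.

The closed span of all such subbimodules is coarse. It is invariant on both sides under the normalizer of $B$, which generates $M$. By Fact 1, it equals $\mathcal H_r$.

To conclude, write $P\wr H=q(\mathbb M_k\otimes M)q$ with $P_H=q(\mathbb M_k\otimes B)q$. The $(P\wr H)$-bimodules $q\cdot(\mathbb M_k\otimes\mathcal H_r)\cdot q$ are coarse over $P_H$. By (4.c), the normalizations $\xi_r$ of the vectors $q\cdot1\cdot q$ are asymptotically central as $r\to0$.

Let $T_r$ be the density of the normal state that $\xi_r$ defines on $P_H\overline\otimes P_H^{\rm op}=(P\overline\otimes P^{\rm op})_H$. For every $h\in H$,
$$\|\sigma_h(T_r^{1/2})-T_r^{1/2}\|_2^2\le2\|v_h\xi_r-\xi_rv_h\|\to0 .$$
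On the orthogonal complement of the scalars, the Koopman representation of a Bernoulli shift embeds into a multiple of the regular representation. Since $H$ is non-amenable, $\|T_r^{1/2}-1\|_2\to0$. For a trace zero unitary $b\in P_H$ this gives $\langle b\xi_rb^*,\xi_r\rangle\to0$, contrary to asymptotic centrality. $\blacksquare$

## 5. Wreath products with hyperfinite base.

We return to the algebra $\mathcal N$ of Section 1 and its center $Z$. The first result needs no assumption on the groups. Its proof averages over the support of a long tensor, a device which goes back to Ozawa ([Oz]); compare also [CI].

**Proposition 5.1.** *If $N=P=R$, then there is a unital positive $G$-equivariant map $\Psi:\ell^\infty(G)\to Z$.*

*Proof.* If $G$ is amenable, take an invariant mean. Otherwise $M$ is not hyperfinite, so $H$ is non-amenable and Proposition 4.2 applies.

Let $\mathcal N_m\simeq A\otimes B_m^{\rm op}$ be the subalgebra of $\mathcal N$ generated by the left action of $A$ and the right action of $B_m$. These algebras are $G$-invariant, and their union $\mathcal N_\infty$ is weakly dense in $\mathcal N$. Put $\mathcal L=L^2(A)\otimes L^2(B^{\rm op})$. For a faithful normal state $\phi$ on $\mathcal N$, let $\xi_\phi$ be its positive vector in the standard form $L^2(\mathcal N)$. Let $\xi_{\phi,m}\in L^2(\mathcal N_m)\subset\mathcal L$ be the positive vector of $\phi|_{\mathcal N_m}$.

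We use the formula of Pusz and Woronowicz ([PW]):
$$\langle x\xi_\phi,\xi_\psi x\rangle=\frac1\pi\int_0^\infty\inf_{y\in\mathcal N}\big\{\phi((x-y)^*(x-y))+\lambda\psi(yy^*)\big\}\,\lambda^{-3/2}\,d\lambda .$$
To see it, recall that the closure of $y\xi_\phi\mapsto\xi_\psi y$ is $\Delta^{1/2}$, where $\Delta$ is the relative modular operator. The infimum equals $\langle\lambda\Delta(1+\lambda\Delta)^{-1}x\xi_\phi,x\xi_\phi\rangle$, and the formula follows from the spectral theorem.

The same formula holds in each $\mathcal N_m$. For $x\in\mathcal N_\infty$, Kaplansky's density theorem shows that the infima over $\mathcal N_m$ decrease to the infimum over $\mathcal N$. By dominated convergence and polarization,
$$\langle x\xi_{\phi,m},\xi_{\psi,m}y\rangle\to\langle x\xi_\phi,\xi_\psi y\rangle,\qquad\forall x,y\in\mathcal N_\infty .$$
Fix a free ultrafilter $\omega$. It follows that there is an isometry $V:L^2(\mathcal N)\to\mathcal L^\omega$ such that
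$$V(x\xi_\phi y)=(x\xi_{\phi,m}y)_m$$
for all $x,y\in\mathcal N_\infty$ and all faithful normal states $\phi$ simultaneously. It is $\mathcal N_\infty$-bimodular. It also intertwines the standard implementation of $G$ on $L^2(\mathcal N)$ with $\sigma\otimes1$, since both send the vector of $\phi$ to the vector of $\phi\circ\sigma_g^{-1}$.

Write $A=(\mathbb M_2)_I$, with $I=G\times\mathbb N$. The elementary tensors of Pauli matrices form an orthonormal basis of $L^2(A)$, and each has a finite support $S\subset I$. Let $Q_d$ be the projection of $\mathcal L$ corresponding to $|S|\le d$.

*Claim. We have $Q_d^\omega V=0$ for every $d$.*

On any $A$-bimodule, put $f_i\eta=\eta-\frac14\sum_ww\eta w$, where $w$ runs over $1$ and the three Pauli matrices at $i\in I$. The $f_i$ are commuting projections, and $V$ intertwines them. On $\mathcal L$, $f_i$ is the projection corresponding to $i\in S$. On $L^2(\mathcal N)$, the $f_i$ have a joint spectral measure on the space $\{0,1\}^I$ of subsets of $I$.

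Suppose that this spectral measure charges a finite set $S$. Then some unit vector of $L^2(\mathcal N)$ commutes with the factor $A_1=(\mathbb M_2)_{I\setminus S}$. Its state $\psi$ satisfies $\psi(ay)=\tau(a)\psi(y)$ for $a\in A_1$ and $y\in(\mathbb M_2)_S\otimes B^{\rm op}$. So the GNS space of $\psi$ is a coarse $A$-$B$-bimodule. It carries a normal representation of $\mathcal N$, and therefore embeds into a multiple of $L^2(M)$. This contradicts Proposition 4.2.

For finite $J\subset I$, let $q_J$ be the spectral projection of $\sum_{i\in J}f_i$ for $[0,d]$. We have shown that $q_J\searrow0$ on $L^2(\mathcal N)$ as $J\nearrow I$. Since $Q_d\le q_J$ on $\mathcal L$, we get $\|Q_d^\omega V\eta\|\le\|q_J\eta\|\to0$. This proves the claim.

For $f\in\ell^\infty(G)$, let $T_f\in\mathbb B(L^2(A))\otimes1$ multiply a basis vector with support $S\neq\emptyset$ by
$$|S|^{-1}\sum_{(g,j)\in S}f(g),$$
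and let it vanish on the basis vector $1$. Put $\Psi(f)=V^*T_f^\omega V$. This map is positive and equivariant, and it is unital by the claim.

Left or right multiplication by a Pauli matrix permutes the basis up to scalars, and changes each support by at most one point. On the range of $1-Q_d$, its commutator with $T_f$ therefore has norm at most $2\|f\|_\infty/d$. Also, $T_f$ commutes with both actions of $B^{\rm op}$. By the claim, $\Psi(f)$ commutes with both actions of $\mathcal N$ on $L^2(\mathcal N)$. Thus $\Psi(f)\in Z$. $\blacksquare$

The last step is ergodic theoretic. It adapts the arguments by which Zimmer ([Zi]), Adams ([Ad]) and Monod–Shalom ([MS]) rule out normal amenable subgroups and subrelations.

**Proposition 5.2.** *Let $G\times H$ act non-singularly on a standard probability space $\Omega$, with each of $G$ and $H$ ergodic. Suppose that there is a unital positive $G$-equivariant map $\Psi:\ell^\infty(G)\to L^\infty(\Omega)$. If $G$ satisfies (a) or (b) of Theorem 0.3, then $\Omega$ has an atom whose stabilizer in $G$ is finite.*

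*Proof.* It suffices to find a non-null set $U\subset\Omega$ such that $gU\cap U$ is null for all but finitely many $g\in G$. The orbit relation of $G$ on $U$ is then ergodic with finite classes. So $U$ is a finite set of atoms, each with finite stabilizer.

*Case (a).* We may assume that $\pi$ acts on a separable Hilbert space $E$. Let $G\times H$ act on $\mathcal E=L^\infty(\Omega;E)$, with $H$ acting trivially on $E$. Then $\mathcal E^H=E$.

Suppose first that there is a non-zero $G$-invariant $f\in\mathcal E$. By ergodicity we may assume that $\|f(x)\|=1$ almost everywhere. Choose a unit vector $\xi$ such that $U=\{x\mid\|f(x)-\xi\|<1/2\}$ is non-null. If $gU\cap U$ is non-null, then $\|\pi(g)\xi-\xi\|<1$. As $\pi$ is mixing, this holds for only finitely many $g$, and we are done.

It remains to rule out $\mathcal E^G=0$. We use the following remark. If $\Lambda$ is $G$ or $H$, then every bounded 1-cocycle $\gamma:\Lambda\to\mathcal E$ has the form $\gamma(\lambda)=\lambda f-f$, with $\|f\|\le\sup_\lambda\|\gamma(\lambda)\|$. Indeed, take $-f(x)$ to be the circumcenter of the bounded set $\{\gamma(\lambda)(x)\mid\lambda\in\Lambda\}\subset E$.

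Let $c:G^3\to E$ be a bounded homogeneous 2-cocycle. The formula $\langle\Psi(F),\xi\rangle=\Psi(\langle F(\cdot),\xi\rangle)$ extends $\Psi$ to an equivariant contraction $\ell^\infty(G;E)\to\mathcal E$ which fixes $E$. Put
$$b(g_0,g_1)=\Psi\big(c(\cdot,g_0,g_1)\big).$$
Then $b$ is a bounded $G$-equivariant cochain with $db=c$. For $h\in H$, the difference $hb-b$ is a bounded 1-cocycle. By the remark,
$$(hb-b)(g_0,g_1)=g_1f_h-g_0f_h$$
for some $f_h\in\mathcal E$ with $\|f_h\|\le2\|c\|_\infty$.

If $\mathcal E^G=0$, then $f_h$ is unique, so $h\mapsto f_h$ is a bounded 1-cocycle of $H$. By the remark again, $f_h=hf-f$ for some $f\in\mathcal E$. The cochain $b(g_0,g_1)-g_1f+g_0f$ is then $H$-invariant, so it takes values in $E$. Its coboundary is $c$. Thus $H_b^2(G,\pi)=0$, contrary to (a).

*Case (b).* Let $\mathbf G$ be the Lie group and let $Y$ be its Furstenberg boundary. We use three facts from [Zi], Section 3.2. The group $\mathbf G$ fixes no probability measure on $Y$. For every $k$, the $\mathbf G$-orbits in $\operatorname{Prob}(Y^k)$ are locally closed. The stabilizers of points of $\operatorname{Prob}(Y^k)$ are Zariski closed in $\mathbf G$.

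Evaluation along a $G$-orbit gives an equivariant map $C(Y)\to\ell^\infty(G)$. Composing it with $\Psi$, we obtain a measurable $G$-equivariant map $\mu:\Omega\to\operatorname{Prob}(Y)$. Put
$$S(x)=\bigcap_{h\in H}\operatorname{Stab}_{\mathbf G}\mu(hx).$$
This is an $H$-invariant measurable map into the space of closed subgroups of $\mathbf G$, so it is essentially constant. Its value is a proper Zariski closed subgroup normalized by $G$. By Zariski density it is normal in $\mathbf G$, and hence trivial.

By the descending chain condition, there is a finite set $F\subset H$ such that $\nu(x)=\bigotimes_{h\in F}\mu(hx)$ has trivial stabilizer for $x$ in a non-null set. Since orbits are locally closed and $G$ is ergodic, $\nu$ takes almost all its values in one orbit. That orbit is a copy of $\mathbf G$. We thus have a measurable $G$-equivariant map $\Omega\to\mathbf G$. As $G$ is discrete, the preimage $U$ of a sufficiently large compact set has the required property. $\blacksquare$

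*Proof of Theorem 0.3.* If $P$ were not hyperfinite, then Corollary 2.3, applied to $P\wr H\simeq(R\wr G)^{1/t}$, would show that $R$ is not hyperfinite. So $P\simeq R$.

By Propositions 5.1 and 5.2, applied to $Z=L^\infty(\Omega)$, the algebra $Z$ has a minimal projection with finite stabilizer $K\subset G$. Lemma 1.4 shows that $K$ is normal. It also provides the normal subgroup $L\subset H$, the isomorphism $G/K\simeq H/L$ and the unitary conjugacy. Finally, $P_H\rtimes L$ is stably isomorphic to the hyperfinite factor $R_G\rtimes K$, so $L$ is amenable. $\blacksquare$
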